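\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\gr}{\op{gr}}
\newcommand{\tr}{\op{tr}}

\begin{document}

\title{Unipotent Characters and Nilpotent Coadjoint Orbits}
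\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E46}
\keywords{Nilpotent Orbit, The Orbit Method, Kirillov's Character Formula, Unipotent Representation, Special Piece}

\begin{abstract}
The orbit method predicts that the character of a unitary representation can be read off from a coadjoint orbit. For semisimple orbits of real reductive groups, this was made precise by Rossmann and by Harris and Oshima. We prove such a formula for nilpotent orbits. The Lie algebra character of every special unipotent representation with integral infinitesimal character is the Fourier transform of a linear combination of canonical contours, one for each real orbit in a special piece. The coefficients are Lefschetz numbers on a smooth cover of that piece. When the dual orbit is distinguished, they are given in closed form by the admissible orbit datum. The formula extends to orbits with an arbitrary semisimple part. It is a counterpart for real groups of the Barbasch--Vogan character formula for complex groups.
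\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a simply connected, complex semisimple algebraic group, and let $G_\R\subset G$ be a real form. Write $K$ for the complexification of a maximal compact subgroup of $G_\R$, and write $\g=\mathfrak{k}\oplus\p$ for the Cartan decomposition. Let $X$ be the flag variety, of dimension $n$. Let $\h$ be the universal Cartan subalgebra, $W$ the Weyl group, and $D$ the product of the positive roots. We identify $\h$ with $\h^*$ by the Killing form.

If $M$ is a Harish-Chandra module, then $\theta(M)$ denotes its Lie algebra character. This is the pullback of the distribution character to $\g_\R$, multiplied by the square root of the Jacobian of $\exp$. If $\cO\subset\sqrt{-1}\g_\R^*$ is a coadjoint orbit, then $\cF[\cO]$ denotes the Fourier transform of its Liouville measure. When $\cO$ is nilpotent, $\cO_K\subset\p^*$ is its Kostant--Sekiguchi partner.

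Kirillov's formula $\theta(M)=\cF[\cO]$ holds for regular semisimple orbits, by a theorem of Rossmann \cite{Ro78}. Harris and Oshima \cite{HO} treated all semisimple orbits in the good range. They replace $\cO$ by a contour in $\g^*$ that fibers over $\cO$ with compact fibers. Their article ends with a problem: construct such a contour for a general orbital parameter, and show that its Fourier transform is the character of a unitary representation. The essential case is that of a nilpotent orbit, where induction is no longer available. We solve this problem for Arthur's unipotent representations with integral infinitesimal character, and for the representations induced from them.

Let $\bO^\vee$ be an even nilpotent orbit in the Langlands dual Lie algebra. Let $\lambda\in\h^*$ be half of its dominant neutral element, and let $W_\lambda$ be the stabilizer of $\lambda$. Let $I\subset U(\g)$ be the maximal ideal with infinitesimal character $\lambda$. Its associated variety is the closure of a special orbit $\bO$. The irreducible Harish-Chandra modules annihilated by $I$ are called \emph{special unipotent} \cite{BV85,ABV}. The evenness of $\bO^\vee$ says precisely that $\lambda$ is integral. The \emph{special piece} $P$ is what remains of $\overline{\bO}$ after the closures of all smaller special orbits have been removed.

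Let $\cO$ be a real form of an orbit $\bO'\subset P$, and put $d=n-\frac12\dim\bO'$. Let $\sigma=\sigma_{\bO'}$ be the Springer representation attached to $\bO'$ and the trivial local system. We realize it in the polynomials of degree $d$ on $\h$. It occurs there exactly once, and it does not occur in lower degrees. On each connected component of the regular set of a Cartan subalgebra of $\g_\R$, one has $\cF[\cO]=q/D$ with $q\in\sigma$ \cite{Ro90}. Choose a real basis $\{f_i\}$ of $\sigma$ with $f_i(\partial)f_j=\delta_{ij}$. For a polynomial $q$, put
\begin{equation}\label{eq:T}
(T_\lambda q)(H)=\frac1N\sum_{w\in W}q(w\lambda)\,e^{\langle w\lambda,H\rangle},
\qquad N=\frac{|W|}{\dim\sigma}\sum_i f_i(\lambda)^2 .
\end{equation}
We will see that $N\neq0$. Define $\theta(\cO,\lambda)$, one component at a time, by the substitution
\begin{equation}\label{eq:theta}
\cF[\cO]=\frac qD\quad\longmapsto\quad\theta(\cO,\lambda)=\frac{T_\lambda q}{D}.
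\end{equation}

This function is the Fourier transform of a canonical contour $\cC(\cO,\lambda)$, constructed in Section~\ref{subsec:contours}. The part of the contour lying over $\cO$ is
\begin{equation}\label{eq:contour}
\{\xi+\lambda_x\mid \xi\in\cO,\ x\in c_\xi\}\subset\g^*.
\end{equation}
Here $x\mapsto\lambda_x$ is the map from $X$ onto the orbit of $\lambda$ under the compact form of $G$. The fiber $c_\xi$ is the unique top-dimensional cycle in the Springer fiber of $\xi$ that has $\lambda$-volume one and is invariant under $W_\lambda$ and the stabilizer $G(\xi)$.

It remains to specify coefficients. The algebra $A=U(\g)/I$ is the ring of invariants of a finite group $\Pi$ in an algebra $\tA$, which quantizes a branched cover $\varpi\colon\tZ\to\overline{\bO}$ (see Section~\ref{subsec:bimodules}). We will show that $\tP=\varpi^{-1}(P)$ is smooth. For a Harish-Chandra $A$-module $M$, put $\widehat M=\tA\otimes_AM$. Then $\gr\widehat M$ is a $(K\times\Pi)$-equivariant coherent sheaf on $\tZ$, supported over $\p^*$.

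Let $z\in\tP$ lie over $\p^*$, with stabilizer $\Pi_z$, and put $N_z=T_z\tP/T_z(G\cdot z)$. Let $\Pi_z^{\rm ell}$ be the set of $\gamma\in\Pi_z$ that fix no nonzero vector of $N_z$. For such $\gamma$, define the Lefschetz number
\begin{equation}\label{eq:ell}
\ell_z(\gamma)=\frac{\sum_i(-1)^i\tr\bigl(\gamma,\op{Tor}_i^{\tP}(\gr\widehat M,\C_{\tP^\gamma})_\eta\bigr)}{\det(1-\gamma,N_z^*)} .
\end{equation}
Here $\C_{\tP^\gamma}$ is the structure sheaf of the fixed locus and $\eta$ is the generic point of $K\cdot z$. The modules in the numerator have finite length, and the trace counts each eigenvalue with the length of its eigenspace. If $\varpi(z)\in\cO_K$, put
\begin{equation}\label{eq:c}
c(M,\cO)=\frac1{|\Pi_z|}\sum_{\gamma\in\Pi_z^{\rm ell}}\ell_z(\gamma).
\end{equation}
For $\cO\subset\bO$, this is the multiplicity of $\cO_K$ in the associated cycle of $M$.

\begin{theorem}\label{thm:main}
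Let $\bO^\vee$ be even, and let $M$ be a Harish-Chandra module annihilated by $I$. Then
\[
\theta(M)=\sum_{\cO}c(M,\cO)\,\theta(\cO,\lambda)=\cF\Bigl[\sum_{\cO}c(M,\cO)\,\cC(\cO,\lambda)\Bigr],
\]
where $\cO$ runs over the $G_\R$-orbits in $P\cap\sqrt{-1}\g_\R^*$.
\end{theorem}

This is an exact identity of distributions on all of $\g_\R$. Every distinguished orbit is even, and in that case the coefficients depend explicitly on the orbital parameter. An admissible orbital parameter $(\cO,\Gamma)$ with $\cO\subset\bO$ amounts to an irreducible admissible vector bundle $E$ on $\cO_K$ \cite[\S7]{Vo91}. Let $Y\subset\tP$ be the closure of one $K$-orbit lying over $\cO_K$, and let $\Pi_Y\subset\Pi$ be its stabilizer. Yu \cite{Yu} proved that $Y$ is smooth and that $\varpi^*E$ extends canonically to a vector bundle $\overline E$ on $Y$. He attached to these data an irreducible unitary representation $\pi(\cO,\Gamma)$.

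\begin{theorem}\label{thm:distinguished}
Let $\g$ be simple and let $\bO^\vee$ be distinguished. For an admissible orbital parameter $(\cO,\Gamma)$ with $\cO\subset\bO$, define
\[
\cC(\cO,\Gamma)=\sum_{\cO'}\Biggl(\frac1{|\Pi_Y|}\sum_{\substack{y\in Y\\ \varpi(y)=e'}}\ \sum_{\gamma\in\Pi_Y\cap\Pi_y^{\rm ell}}
\frac{\tr(\gamma,\overline E_y)}{\det\bigl(1-\gamma,(T_yY/T_y(K\cdot y))^*\bigr)}\Biggr)\cC(\cO',\lambda),
\]
where $\cO'$ runs over the real orbits in $P$ and $e'$ is any point of $\cO'_K$. Then
\[
\cF[\cC(\cO,\Gamma)]=\theta(\pi(\cO,\Gamma)).
\]
\end{theorem}

The coefficient of $\cC(\cO,\lambda)$ is $\dim\Gamma$. The remaining terms lie over the boundary of $\cO$. They have the shape of the twisted sectors in Kawasaki's Riemann--Roch formula \cite{Ka}, and they cannot be omitted (see Section~\ref{subsec:examples}).

Next, we allow a semisimple part. Let $s\in\sqrt{-1}\g_\R^*$ be semisimple, with stabilizer $L$ and Weyl group $W_L$. Let $M$ be a genuine Harish-Chandra module for the Duflo double cover of $L_\R$. Assume that the center of $\fl$ acts by $s$, and that $M$ is annihilated by the special unipotent ideal of $[\fl,\fl]$ attached to an even orbit. Write $\lambda$ for the infinitesimal character of that ideal.

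We apply the cohomological and parabolic induction of \cite[\S2]{HO} to $M$ in place of a unitary character. The resulting representation $\pi(s,M)$ is unitary whenever $M$ is \cite[Chapter XII]{KV}. If $\cO'$ is a nilpotent $L_\R$-orbit in the special piece and $\cO=G_\R\cdot(s+\cO')$, then on each component
\[
\cF[\cO](H)=\frac1{D(H)}\sum_{w\in W/W_L}e^{\langle ws,H\rangle}q_w(w^{-1}H)
\]
for certain polynomials $q_w$. Define $\theta(\cO,\lambda)$ by replacing each $q_w$ with $T_\lambda q_w$, where \eqref{eq:T} is formed with $W_L$ and the Springer representation of $\cO'$.

\begin{theorem}\label{thm:general}
With the coefficients \eqref{eq:c} computed for $[\fl,\fl]$, we have
\[
\theta(\pi(s,M))=\sum_{\cO'}c(M,\cO')\,\theta\bigl(G_\R\cdot(s+\cO'),\lambda\bigr).
\]
\end{theorem}

When $M$ is one-dimensional, the only term is $\cO'=\{0\}$, and we obtain the character studied in \cite{HO}. Induction from unipotent packets produces every Arthur packet \cite{AIMV}, which is one reason to be interested in these formulas.

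For a complex group, the unipotent characters were computed by Barbasch and Vogan \cite{BV85}. Their characters are combinations of pieces that each transform under a single representation of $W$, and we borrow this idea. For real groups, Schmid and Vilonen express every character through a characteristic cycle \cite{SV98}, but that cycle is not known for a general unipotent representation. Their proof of the Barbasch--Vogan conjecture \cite{SV00} identifies the leading asymptotic term of the character. The packets of \cite{ABV} describe unipotent characters by microlocal geometry on the dual group, and Barbasch and Trapa \cite{BT} used special pieces of the dual group to study their stable combinations. The proposal to approach singular orbits through their characters goes back to Vergne \cite{Ve}.

Our proof has three steps. In Section~\ref{sec:reduction}, we use $\Pi$ to split $M$ into virtual modules $M^\gamma$, each governed by one Springer representation. The character of $M^\gamma$ is then determined by its leading term. In Section~\ref{sec:RR}, we identify that leading term with the top term of an equivariant Riemann--Roch class. The associated cycle of an individual constituent does not detect it, because the generic multiplicities cancel. In Section~\ref{sec:proof}, we evaluate the Riemann--Roch class by localization on $\tP$. We do not treat nonintegral $\lambda$, and we describe characters only on the Lie algebra (see Section~\ref{subsec:conjectures}).

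\section{Special Pieces and Unipotent Representations}\label{sec:unipotent}

In this section, we collect the facts about $P$ and $I$ that are used in the sequel.

\subsection{Special Pieces and Springer Representations}\label{subsec:pieces}

Let $\bar A$ be Lusztig's canonical quotient for $\bO$, which is isomorphic to that for $\bO^\vee$. Write $k(\cdot)$ for the number of conjugacy classes of a finite group. We use the following results of \cite{Lu,FJLS,JLSY}.
\begin{enumerate}[(P1)]
\item The variety $P$ is normal and open in $\overline\bO$, and it has a unique minimal orbit. The Slodowy slice in $P$ at a point $e_m$ of this orbit is the quotient of a vector space by a finite group $H$. The intersection of the slice with $\bO$ has fundamental group $H$.
\item The number of orbits in $P$ is $k(H)$, and $k(H)\le k(\bar A)$. (For simple $\g$, the group $H$ embeds in $\bar A$, and either $\bar A$ is abelian, or $H=1$, or $H=\bar A$.)
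\item Suppose a Galois cover of $\bO$ has the property that $H$ maps isomorphically onto its Galois group. Then its affinization is smooth over $P$ and has exactly one point over $e_m$.
\end{enumerate}

Let $\cS$ be the set of irreducible representations of $W$ that lie in the two-sided cell of $\sigma_\bO$ and have a nonzero $W_\lambda$-fixed vector. By \cite[\S5]{BV85}, we have $|\cS|=k(\bar A)$ and $\dim\sigma^{W_\lambda}=1$ for $\sigma\in\cS$. Moreover, any irreducible representation with a nonzero $W_\lambda$-fixed vector lies in a cell whose special orbit has $\bO$ in its closure.

\begin{lemma}\label{lem:cell}
The map $\bO'\mapsto\sigma_{\bO'}$ is a bijection from the set of orbits in $P$ onto $\cS$. Each of these representations contains a polynomial that does not vanish at $\lambda$.
\end{lemma}

\begin{proof}
To a conjugacy class $C\subset\bar A$, Sommers \cite{So} attaches an orbit $\bO_C\subset\g^*$ as follows. One represents $C$ by a pseudo-Levi subalgebra $\mathfrak m^\vee$ and a distinguished nilpotent element $e^\vee\in\mathfrak m^\vee\cap\bO^\vee$. Let $\sigma'$ be the special representation of the Weyl group of $\mathfrak m^\vee$ attached to the dual of the orbit of $e^\vee$. Then $\sigma_{\bO_C}$ is the $W$-span of $\sigma'$.

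After conjugation, $\lambda$ is half the neutral element of $e^\vee$ in $\mathfrak m^\vee$. Consider the maximal ideal with infinitesimal character $\lambda$ for the Lie algebra dual to $\mathfrak m^\vee$. Its Goldie rank polynomial lies in $\sigma'$ \cite{Jo,BV85}, and its value at the dominant conjugate of $\lambda$ is a Goldie rank, hence nonzero. Thus evaluation at $\lambda$ is a nonzero $W_\lambda$-invariant functional on $\sigma_{\bO_C}$.

By \cite{So} and \cite[Theorem 1 and \S2]{Ac}, the orbits $\bO_C$ are distinct and lie in $\overline\bO$. By \cite{Lu}, the special orbit in the cell of $\sigma_{\bO_C}$ is the one whose special piece contains $\bO_C$. This special orbit lies in $\overline\bO$. It also has $\bO$ in its closure, because $\sigma_{\bO_C}^{W_\lambda}\ne0$. Hence $\bO_C\subset P$ and $\sigma_{\bO_C}\in\cS$. There are $k(\bar A)$ such orbits, so they exhaust $\cS$, and by (P2) they exhaust $P$.
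\end{proof}

In particular, the constant $N$ in \eqref{eq:T} is positive.

\subsection{Harish-Chandra Bimodules}\label{subsec:bimodules}

Losev, Mason-Brown and Matvieievskyi prove the following \cite[Chapters 6 and 9]{LMM}. There is a finite cover $\widetilde\bO\to\bO$, with automorphism group $\Pi$ and affinization $\tZ$. There is a filtered algebra $\tA$ with an action of $G\times\Pi$, such that $\gr\tA=\C[\tZ]$ and $\tA^\Pi=A$. The functor
\begin{equation}\label{eq:bimodules}
\rho\longmapsto B_\rho=(\tA\otimes\rho)^\Pi
\end{equation}
is a monoidal equivalence from representations of $\Pi$ to Harish-Chandra $A$-bimodules.

The cover is Galois. Indeed, by \cite{LMM} the degree of $\tZ/\Pi$ over $\overline\bO$ is the number of irreducible modules for the finite $W$-algebra that lie over $I$. By \cite{LO}, this number is the dimension of the space of $W$-maps from $\bigoplus_{\sigma\in\cS}\sigma$ to the top cohomology of the Springer fiber of $\bO$. That dimension is one by Lemma~\ref{lem:cell}. Since $P$ is normal, $P=\tP/\Pi$.

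We record two formal consequences of \eqref{eq:bimodules}. Each $B_\rho$ has a dual, so $B_\rho\otimes_A(\cdot)$ is exact. Also, $\tA$ is a Galois extension of $A$, so that
\begin{equation}\label{eq:galois}
\tA\otimes_AV^\Pi\simeq V\quad\text{for every $\Pi$-equivariant $\tA$-module $V$.}
\end{equation}

Harish-Chandra $A$-bimodules are the unipotent representations of $G$ viewed as a real group. By \cite[Theorem III]{BV85}, their complexified Grothendieck group has the basis
\begin{equation}\label{eq:R}
R_\sigma=\sum_{w\in W}\tr\sigma(w)\,X(\lambda,w\lambda),\qquad\sigma\in\cS,
\end{equation}
where $X(\cdot,\cdot)$ denotes a principal series representation. In particular, $k(\Pi)=k(\bar A)$.

\subsection{Yu's Construction}\label{subsec:Yu}

This subsection is needed only for Theorem~\ref{thm:distinguished}. Let $\g$ be simple and $\bO^\vee$ distinguished. Then $\widetilde\bO$ is the universal cover of $\bO$. Yu \cite{Yu} shows that $Y$ is a smooth Lagrangian subvariety, and that $\varpi^*E$ extends uniquely to a twisted local system $\overline E$ on $Y$. Using \cite{LY}, he quantizes $\overline E$. This yields a $\Pi_Y$-equivariant $\tA$-module $V$ with $\gr V=\overline E$ over $\tP$, and $V^{\Pi_Y}$ is the Harish-Chandra module of $\pi(\cO,\Gamma)$. He proves that $(\cO,\Gamma)\mapsto\pi(\cO,\Gamma)$ is a bijection onto the set of special unipotent representations attached to $\bO^\vee$, and that all of them are unitary.

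\section{Reduction to a Single Springer Representation}\label{sec:reduction}

\subsection{Rossmann's Contours}\label{subsec:contours}

Let $\mu\colon T^*X\to\g^*$ be the moment map, and let $\mu_\nu(x,\xi)=\xi+\nu_x$ be its twist by $\nu\in\h^*$. Put
\[
\mathbf H=H^{\rm BM}_{2n}\bigl(\mu^{-1}(\sqrt{-1}\g_\R^*),\C\bigr).
\]
For $C\in\mathbf H$, let $\theta_C(\nu)=\cF[\mu_\nu(C)]$ be the Fourier transform used in \cite{SV98,HO}. The integral is taken on $T^*X$, so it makes sense for singular $\nu$ and is entire in $\nu$. We need three results of Rossmann \cite{Ro90}, with the normalizations of \cite{SV00}.
\begin{enumerate}[(R1)]
\item On each component of the regular set of a Cartan subalgebra,
\[
D(H)\,\theta_C(\nu)(H)=\sum_{w\in W}a_we^{\langle w\nu,H\rangle},
\]
with $a_w$ independent of $\nu$. The class $C$ is determined by $\theta_C(\nu)$ for any one regular $\nu$. The group $W$ acts on $\mathbf H$, and $\theta_{wC}(\nu)=\theta_C(w^{-1}\nu)$.
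\item The classes lying over the closure of a nilpotent orbit $\bO'$ form a submodule. Let $\cO_j$ be the real forms of $\bO'$, and choose $\xi_j\in\cO_j$. Taking fibers identifies the quotient of this submodule by the classes lying over the boundary with $\bigoplus_jH_{2d}(X^{\xi_j})^{G_\R(\xi_j)}$. Here $X^{\xi}=\mu^{-1}(\xi)$, and $W$ acts by Springer's action.
\item Suppose $C$ lies over $\overline{\bO'}$ and has fibers $c_j$. Put $p_j(\nu)=\int_{c_j}\nu^d/d!$, where $\nu$ is viewed as a class in $H^2(X)$. Then the Taylor expansion of $\theta_C(\nu)$ at $\nu=0$ begins in degree at least $d$, and its term of degree $d$ is $\sum_jp_j(\nu)\cF[\cO_j]$.
\end{enumerate}

The next lemma recovers an exponential sum from its leading term.

\begin{lemma}\label{lem:schur}
Let $\sigma\in\cS$ have degree $d$. Suppose that $f(\nu,H)=\sum_wa_we^{\langle w\nu,H\rangle}$ is $\sigma$-isotypic as a function of $\nu$, and let $f_d$ be its term of degree $d$ in $\nu$. Then $f(\lambda,\cdot)=T_\lambda\bigl(f_d(\lambda,\cdot)\bigr)$.
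\end{lemma}

\begin{proof}
Averaging over $W_\lambda$ changes neither side. We may therefore assume that $w\mapsto a_w$ is a matrix coefficient of $\sigma$ that is right invariant under $W_\lambda$. Such coefficients form a space of dimension $\dim\sigma$, because $\dim\sigma^{W_\lambda}=1$. By Lemma~\ref{lem:cell}, the map $q\mapsto(q(w\lambda))_w$ embeds $\sigma$ in this space. So $a_w=q(w\lambda)$ for some $q\in\sigma$, and
\[
f_d(\lambda,H)=\sum_wq(w\lambda)\,\langle w\lambda,H\rangle^d/d!.
\]
The right side is a $W$-equivariant linear function of $q$. Since $\sigma$ occurs once in degree $d$, it is a scalar multiple of $q(H)$. Applying $f_i(\partial)$ to $\langle w\lambda,H\rangle^d/d!$ gives $f_i(w\lambda)$. Hence the trace of this scalar operator is $\sum_{w,i}f_i(w\lambda)^2=N\dim\sigma$. Thus $f_d(\lambda,\cdot)=Nq$, and $T_\lambda(Nq)=f(\lambda,\cdot)$.
\end{proof}

\begin{proposition}\label{prop:contour}
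Let $\bO'\subset P$ have real forms $\cO_j$, and put $\sigma=\sigma_{\bO'}$. Every $\sigma$-isotypic class $C\in\mathbf H$ lies over $\overline{\bO'}$. The map $C\mapsto(p_j)_j$ is an isomorphism from the $\sigma$-isotypic part of $\mathbf H$ onto $\bigoplus_j\sigma$, and
\begin{equation}\label{eq:isotypic}
\theta_C(\lambda)=\sum_jp_j(\lambda)\,\theta(\cO_j,\lambda).
\end{equation}
\end{proposition}

\begin{proof}
By the Springer correspondence, $\sigma$ occurs in the subquotients of (R2) only for the orbit $\bO'$. There it occurs once for each $j$, as the subspace of $G(\xi_j)$-invariants. The map $c_j\mapsto p_j$ identifies that subspace with $\sigma$. This proves the first two assertions. For \eqref{eq:isotypic}, apply Lemma~\ref{lem:schur} to $f=D\theta_C$. By (R3), we have $f_d(\lambda,\cdot)=\sum_jp_j(\lambda)D\cF[\cO_j]$.
\end{proof}

The $W_\lambda$-fixed line in $\sigma$ is spanned by $\sum_if_i(\lambda)f_i$. It therefore contains a unique polynomial $p$ with $p(\lambda)=1$. Let $C$ be the $\sigma$-isotypic class with $p_j=p$ and $p_i=0$ for $i\ne j$, and \emph{define} $\cC(\cO_j,\lambda)=\mu_\lambda(C)$. Over $\cO_j$ it is given by \eqref{eq:contour}. The isotypic condition determines how it is closed up over the boundary of $\cO_j$. By \eqref{eq:isotypic},
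\begin{equation}\label{eq:FC}
\cF[\cC(\cO_j,\lambda)]=\theta(\cO_j,\lambda).
\end{equation}

\subsection{Decomposition of a Unipotent Module}\label{subsec:sectors}

Let $\cK$ be the complexified Grothendieck group of $K$-equivariant coherent $\mathcal D_X$-modules. For $\cV\in\cK$ and an integral weight $\nu$, let $\cV_\nu$ be the Euler characteristic of the twist of $\cV$ with infinitesimal character $\nu$. The $\cV_\nu$ form a coherent family, and $W$ acts on $\cK$ by $(w\cV)_\nu=\cV_{w^{-1}\nu}$ \cite[Chapter 7]{Vo81}. Every virtual module with infinitesimal character $\lambda$ has the form $\cV_\lambda$. After averaging, we may take $\cV$ to be fixed by $W_\lambda$.

Let $M$ be a Harish-Chandra $A$-module. Then $\widehat M=\bigoplus_\rho\rho^*\otimes(B_\rho\otimes_AM)$, where $\rho$ runs over the irreducible representations of $\Pi$. For $\gamma\in\Pi$, define the virtual module
\[
M^\gamma=\sum_\rho\tr(\gamma,\rho^*)\,[B_\rho\otimes_AM].
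\]
The orthogonality relations and \eqref{eq:bimodules} give
\begin{equation}\label{eq:sectors}
[M]=\frac1{|\Pi|}\sum_{\gamma\in\Pi}M^\gamma,\qquad B_\rho\otimes_AM^\gamma=\tr(\gamma,\rho)\,M^\gamma.
\end{equation}
We define the virtual bimodule $A^\gamma$ in the same way. It is nonzero, because the $B_\rho$ are distinct simple bimodules.

\begin{lemma}\label{lem:sectors}
For each $\gamma\in\Pi$, there is $\sigma_\gamma\in\cS$ such that $A^\gamma$ is a nonzero multiple of $R_{\sigma_\gamma}$. For every $M$, there is a $\sigma_\gamma$-isotypic $\cV\in\cK$ with $M^\gamma=\cV_\lambda$.
\end{lemma}

\begin{proof}
Let $\epsilon\in\C[W]$ be the averaging idempotent of $W_\lambda$, and put $\mathcal H=\epsilon\,\C[W]\epsilon$. Consider functors $\Phi$ that translate from $\lambda$ to a regular dominant weight, apply a sequence of wall-crossing functors, and translate back to $\lambda$. The first step applies $|W_\lambda|\epsilon$ to a coherent family. Crossing the wall of a simple reflection $r$ applies $1+r$, and these elements generate $\C[W]$. It follows that $\mathcal H$ acts on virtual modules with infinitesimal character $\lambda$ through linear combinations of the functors $\Phi$. It also follows that $\cV\mapsto\cV_\lambda$ is an $\mathcal H$-equivariant surjection from $\cK^{W_\lambda}$.

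Each $\Phi$ is exact and commutes with direct sums, so $\Phi(M)=\Phi(A)\otimes_AM$. The Harish-Chandra bimodule $\Phi(A)$ is annihilated by $I$ on the right. The left annihilator of any composition factor has infinitesimal character $\lambda$, so it is contained in $I$. Its quotient has the same Gelfand--Kirillov dimension as $A$, so it equals $I$. Hence all composition factors of $\Phi(A)$ are among the $B_\rho$. These are flat as right $A$-modules, and therefore
\[
[\Phi(M)]=\sum_\rho[\Phi(A):B_\rho]\,[B_\rho\otimes_AM].
\]
By \eqref{eq:sectors}, every element of $\mathcal H$ acts on $M^\gamma$ by a scalar that depends only on $\gamma$. It acts on $A^\gamma$, from the left, by the same scalar.

The simple $\mathcal H$-modules are the nonzero spaces $\sigma^{W_\lambda}$, and they are pairwise nonisomorphic. The basis vector $R_\sigma$ in \eqref{eq:R} spans a copy of $\sigma^{W_\lambda}$. So the eigenvector $A^\gamma$ is a multiple of a single $R_{\sigma_\gamma}$. Then $M^\gamma$ lies in the $\sigma_\gamma^{W_\lambda}$-isotypic component for $\mathcal H$. Since $\mathcal H$ is semisimple, $M^\gamma$ lifts to the same isotypic component of $\cK^{W_\lambda}$.
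\end{proof}

\section{The Schmid--Vilonen Correspondence and Riemann--Roch}\label{sec:RR}

We need three results on characteristic cycles. They are statements about cycles, linear in $\cV$, so they apply to virtual modules.
\begin{enumerate}[(S1)]
\item For $\cV\in\cK$, there is a class $C(\cV)\in\mathbf H$ with $\theta(\cV_\nu)=\theta_{C(\cV)}(\nu)$ for all integral $\nu$ \cite{SV98}, \cite[\S2]{SV00}. By (R1), the map $\cV\mapsto C(\cV)$ is $W$-equivariant.
\item The characteristic cycle $\op{CC}(\cV)\in H^{\rm BM}_{2n}(\mu^{-1}(\p^*))$ depends $W$-equivariantly on $\cV$ \cite{Ta}. This homology group is filtered by nilpotent orbits as in (R2), with $K$ in place of $G_\R$.
\item Suppose that $\op{CC}(\cV)$ lies over $\overline{\bO'}$. Then the integral of $\nu^d/d!$ over its fiber at a point of $\cO_{j,K}$ is the polynomial $p_j(\nu)$ attached to $C(\cV)$ in (R3). This is the commutativity of the lower squares of diagram (7.1) in \cite{SV00}, which rests on Theorems 3.7 and 6.3 there.
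\end{enumerate}

For a $K$-variety $Z$, let $\tau$ be the equivariant Riemann--Roch map \cite{EG00}. It sends the Grothendieck group of equivariant coherent sheaves on $Z$ to $\prod_kH^{K}_{2k}(Z,\C)$, the completed equivariant Borel--Moore homology. We call $k$ the \emph{dimension} of a component. The map $\tau$ commutes with proper pushforward and with open restriction. It turns tensor product with a vector bundle into multiplication by the Chern character. For a sheaf with support of dimension $k$, the top component of $\tau$ is the $k$-dimensional support cycle.

Every nilpotent $K$-orbit has equivariant homology in even degrees only. So the long exact sequences for locally closed unions of such orbits break into short exact sequences. In particular, closed inclusions are injective on homology, and the fundamental classes of orbit closures are linearly independent.

\begin{proposition}\label{prop:RR}
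Let $\bO'\subset P$ have real forms $\cO_j$, and let $\cV\in\cK$ be $\sigma_{\bO'}$-isotypic. Then there are numbers $c_j$ such that
\begin{align*}
\theta(\cV_\lambda)&=\sum_jc_j\,\theta(\cO_j,\lambda),\\
\tau(\gr\cV_\lambda)&=\sum_jc_j\,[\overline{\cO_{j,K}}]+\text{terms of lower dimension}.
\end{align*}
\end{proposition}

\begin{proof}
By (S1) and Proposition~\ref{prop:contour}, the first equation holds with $c_j=p_j(\lambda)$.

Let $\rho_\g$ be half the sum of the positive roots. The spectral sequence of a good filtration gives $[\gr\cV_\nu]=\mu_*(\gr\cV\otimes\mathcal L_{\nu-\rho_\g})$, where $\mathcal L$ denotes the twisting line bundle. Therefore
\[
\tau(\gr\cV_\nu)=\mu_*\bigl(e^{\nu-\rho_\g}\cap\tau(\gr\cV)\bigr).
\]
The top component of $\tau(\gr\cV)$ is $\op{CC}(\cV)$, in dimension $n$. Hence the component $t_k(\nu)$ of $\tau(\gr\cV_\nu)$ in dimension $k$ is a polynomial in $\nu$ of degree at most $n-k$. Its homogeneous part of degree $n-k$ is
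\[
\mu_*\bigl(\nu^{n-k}\cap\op{CC}(\cV)\bigr)/(n-k)!.
\]

Replacing $\cV$ by $w\cV$ replaces $t_k(\nu)$ by $t_k(w^{-1}\nu)$. So $t_k$ is a $\sigma_{\bO'}$-isotypic polynomial. This representation does not occur in degrees below $d$. Consequently, $t_k=0$ for $k>n-d$, and $t_{n-d}$ is homogeneous of degree $d$. That is,
\[
t_{n-d}(\nu)=\mu_*\bigl(\nu^d\cap\op{CC}(\cV)\bigr)/d!.
\]
By (S2), the cycle $\op{CC}(\cV)$ lies over $\overline{\bO'}\cap\p^*$, a variety of dimension $n-d$. So $t_{n-d}(\nu)$ is a combination of the classes $[\overline{\cO_{j,K}}]$, and its coefficients are integrals over fibers. By (S3), these coefficients are the $p_j(\nu)$. Now put $\nu=\lambda$.
\end{proof}

\section{Proof of the Character Formula}\label{sec:proof}

\subsection{Fixed Loci}\label{subsec:fixed}

Let $\mathcal M$ be a $(K\times\Pi)$-equivariant coherent sheaf on $\tZ$. Write $\tr_\gamma\mathcal M=\sum_\zeta\zeta\,[(\varpi_*\mathcal M)_\zeta]$, where the subscript denotes the $\zeta$-eigensheaf of $\gamma$. By definition,
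\[
[\gr M^\gamma]=\tr_\gamma(\gr\widehat M).
\]

We work over $P$, with sheaves supported on a fixed closed invariant subset. The map $\mathcal M\mapsto\tau(\tr_\gamma\mathcal M)$ factors through the localization of $(K\times\langle\gamma\rangle)$-equivariant $K$-theory at the central element $(1,\gamma)$. The localization theorem \cite{Th,EG05} has two consequences. First, $\tau(\tr_\gamma\mathcal M)$ vanishes over $P$ if $\tP^\gamma$ is empty. Second, suppose that $\tP$ is smooth, and let $i\colon\tP^\gamma\to\tP$ have normal bundle $\mathcal N$. Then, over $P$,
\begin{equation}\label{eq:lefschetz}
\tau(\tr_\gamma\mathcal M)=\varpi_*\left(\frac{\tau\bigl(\tr_\gamma Li^*\mathcal M\bigr)}{\op{ch}\bigl(\tr_\gamma\sum_r(-1)^r\bigwedge^r\mathcal N^*\bigr)}\right),
\end{equation}
where the traces on the right are taken on $\tP^\gamma$. The denominator has constant term $\det(1-\gamma,\mathcal N^*)\ne0$. The same statements hold with $G$ in place of $K$.

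\begin{lemma}\label{lem:fixed}
The variety $\tP$ is smooth. For each $\gamma\in\Pi$, the fixed locus $\tP^\gamma$ is irreducible, and its image is the closure in $P$ of an orbit $\bO_\gamma$. Moreover, $\sigma_\gamma=\sigma_{\bO_\gamma}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cell}, we have $\sigma_\gamma=\sigma_{\bO'}$ for an orbit $\bO'\subset P$. Regard $G$ as a real group. By Lemma~\ref{lem:sectors} and \eqref{eq:R}, the virtual representation $A^\gamma$ is the value at $(\lambda,\lambda)$ of a $(\sigma_\gamma\otimes\sigma_\gamma)$-isotypic family. Its Lie algebra character is nonzero, because every semisimple element of $G$ is an exponential. The orbit $\bO'\times\bO'$ has a single real form, and $[\gr A^\gamma]=\tr_\gamma\C[\tZ]$. Proposition~\ref{prop:RR} therefore gives
\begin{equation}\label{eq:complex}
\tau(\tr_\gamma\C[\tZ])=c\,[\overline{\bO'}]+\text{terms of lower dimension},\qquad c\ne0.
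\end{equation}
This class does not vanish over $P$. Hence $\tP^\gamma$ is nonempty.

Every component of $\tP^\gamma$ is closed and $G$-stable, so its image contains $e_m$. By (P1), the stabilizers of the points over $e_m$ are the conjugates of the image of $H$ in $\Pi$. Thus this image meets every conjugacy class of $\Pi$, and by Jordan's lemma $H\to\Pi$ is surjective. On the other hand, $k(H)\le k(\bar A)=k(\Pi)$, while a proper quotient of $H$ has fewer irreducible representations than $H$. So $H\simeq\Pi$. By (P3), $\tP$ is smooth and has exactly one point over $e_m$.

It follows that $\tP^\gamma$ is smooth and that all of its components pass through this one point. So it is irreducible, and its image is the closure of an orbit $\bO_\gamma$. By \eqref{eq:lefschetz}, the top component of $\tau(\tr_\gamma\C[\tZ])$ over $P$ is a nonzero multiple of $[\overline{\bO_\gamma}]$. Comparing with \eqref{eq:complex}, we obtain $\bO_\gamma=\bO'$.
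\end{proof}

\subsection{Nilpotent Orbits}\label{subsec:nilpotent}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\gamma\in\Pi$, let $\cO_j$ be the real forms of $\bO_\gamma$, and choose $e_j\in\cO_{j,K}$. Lemmas~\ref{lem:sectors} and~\ref{lem:fixed} allow us to apply Proposition~\ref{prop:RR} to $M^\gamma$. We obtain
\[
\theta(M^\gamma)=\sum_jc_j^\gamma\,\theta(\cO_j,\lambda),
\]
where $\sum_jc_j^\gamma[\overline{\cO_{j,K}}]$ is the component of $\tau(\tr_\gamma\gr\widehat M)$ in dimension $\frac12\dim\bO_\gamma$.

The numbers $c_j^\gamma$ can be read off over $P$, where \eqref{eq:lefschetz} applies. The complex $Li^*\gr\widehat M$ is supported on $\tP^\gamma\cap\varpi^{-1}(\p^*)$. This variety has dimension at most $\frac12\dim\bO_\gamma$. Its components of that dimension are the closures of the orbits $K\cdot z$ with $\gamma z=z$ and $\varpi(z)=e_j$ for some $j$. In this dimension, only the support cycle of the numerator of \eqref{eq:lefschetz} and the constant term of its denominator contribute. Hence
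\[
c_j^\gamma=\sum_{\substack{\varpi(z)=e_j\\ \gamma z=z}}\ell_z(\gamma).
\]

Since $\tP^\gamma$ is smooth and irreducible, an element $\gamma\in\Pi_z$ satisfies $\varpi(z)\in\bO_\gamma$ exactly when $\gamma\in\Pi_z^{\rm ell}$. We now sum over $\gamma$ using \eqref{eq:sectors}. If $e\in\cO_K$, then the coefficient of $\theta(\cO,\lambda)$ in $\theta(M)$ is
\begin{equation}\label{eq:c2}
\frac1{|\Pi|}\sum_{\varpi(z)=e}\ \sum_{\gamma\in\Pi_z^{\rm ell}}\ell_z(\gamma).
\end{equation}
The group $\Pi$ acts transitively on $\varpi^{-1}(e)$, so this equals $c(M,\cO)$. The second equality in the theorem is \eqref{eq:FC}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distinguished}]
Let $V$ be as in Section~\ref{subsec:Yu}, and put $M=V^{\Pi_Y}$. By \eqref{eq:galois}, we have $\widehat M=\op{Ind}_{\Pi_Y}^\Pi V$. So, over $P$, the sheaf $\gr\widehat M$ is the direct sum of the translates of $\overline E$. Translates that are not preserved by $\gamma$ contribute nothing to the traces in \eqref{eq:ell}. Hence \eqref{eq:c2} becomes $|\Pi_Y|^{-1}$ times the sum of the Lefschetz numbers of $\overline E$ at the pairs $(y,\gamma)$ listed in the theorem.

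Fix such a pair, and put $N'=T_yY/T_y(K\cdot y)\subset N_y$. The smooth varieties $Y$ and $\tP^\gamma$ meet cleanly in $Y^\gamma$, which coincides with $K\cdot y$ near $y$. The Tor modules in \eqref{eq:ell} therefore have fibers $\overline E_y\otimes\bigwedge^i(N_y/N')^*$. The Lefschetz number is
\[
\frac{\tr(\gamma,\overline E_y)\,\det(1-\gamma,(N_y/N')^*)}{\det(1-\gamma,N_y^*)}
=\frac{\tr(\gamma,\overline E_y)}{\det(1-\gamma,N'^*)} .
\]
The result now follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Orbits with a Semisimple Part}\label{subsec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The argument of Section~\ref{subsec:sectors} applies to the cover of $L_\R$ without change. It writes $[M]$ as a sum of terms $\cV_{s+\lambda}$, one for each orbit $\bO'$ in the special piece of $\fl$, where $\cV$ is a coherent family that is $\sigma_{\bO'}$-isotypic under $W_L$. Fix one term, and put $\sigma=\sigma_{\bO'}$.

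We take cohomological induction as an Euler characteristic, with the sign that makes the middle degree positive. Induction commutes with tensor products by finite-dimensional representations of $G$. So the modules induced from the $\cV_\nu$ form a coherent family, which is again $\sigma$-isotypic under $W_L$. Let $\theta^L(\nu)$ and $\theta^G(\nu)$ be the entire functions, of the form described in (R1), that extend the characters of the two families.

Let $\cO_j$ be the $L_\R$-orbits in $\bO'$. By (R3) and the proof of Theorem~\ref{thm:main}, the Taylor term of degree $d$ of $\theta^L$ at $\nu=s$ is
\[
\sum_jp_j(\nu-s)\,\cF[s+\cO_j],\qquad p_j\in\sigma,\quad p_j(\lambda)=c(M,\cO_j).
\]
We claim that the Taylor term of degree $d$ of $\theta^G$ at $\nu=s$ is
\begin{equation}\label{eq:claim}
\sum_jp_j(\nu-s)\,\cF[G_\R\cdot(s+\cO_j)].
\end{equation}

To prove this, expand $\cV$ in coherent families of standard modules. Each such family is attached to a Cartan subalgebra $\mathfrak t_\R\subset\fl_\R$ and a component $\Omega$ of the set of $L$-regular elements of $\sqrt{-1}\mathfrak t_\R^*$. By \cite{Ro78} and the induced character formula, the entire function extending its character equals $\cF[L_\R\cdot\nu]$ for $\nu\in\Omega$. Induction takes standard families to standard families \cite[Chapter 8]{Vo81}, \cite[Chapter XI]{KV}. The imaginary roots that are positive on $s$ belong to the nilradical of the polarization, since the polarization is admissible. Hence the character of the induced family equals $\cF[G_\R\cdot\nu]$ for $\nu\in\Omega$ near $s$.

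Write $\beta$ for Liouville measures, and let $f\in\sigma$ act as a differential operator in $\nu$. By Harish-Chandra's theory of orbital integrals \cite[Part I]{Va}, the derivatives $f(\partial)\beta_{L_\R\nu}$ and $f(\partial)\beta_{G_\R\nu}$ have tempered limits as $\nu\to s$ within $\Omega$. Summing these limits over the standard families gives tempered distributions $b^L$ and $b^G$. Their Fourier transforms are $f(\partial)\theta^L(s)$ and $f(\partial)\theta^G(s)$. In particular,
\[
b^L=\sum_j(f(\partial)p_j)\,\beta_{s+\cO_j}.
\]

Let $\varphi\in C_c^\infty(\sqrt{-1}\g_\R^*)$. By semisimple descent \cite[Part I]{Va}, there is $\psi\in C_c^\infty(\sqrt{-1}\fl_\R^*)$ with $\beta_{G_\R\xi}(\varphi)=\beta_{L_\R\xi}(\psi)$ for all $\xi$ whose semisimple part is near $s$. Here the Pfaffian on $\g/\fl$ is absorbed into $\psi$. Therefore
\[
b^G(\varphi)=b^L(\psi)=\sum_j(f(\partial)p_j)\,\beta_{G_\R(s+\cO_j)}(\varphi).
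\]
The Taylor term of degree $d$ of $\theta^G$ is $\sigma$-isotypic, so it is determined by its pairings with all $f\in\sigma$. This proves \eqref{eq:claim}.

Finally, on each component of the regular set we may write
\[
D(H)\,\theta^G(s+\nu)(H)=\sum_{w\in W/W_L}e^{\langle ws,H\rangle}F_w(\nu,w^{-1}H),
\]
where each $F_w$ is a $\sigma$-isotypic exponential sum over $W_L$. The functions $e^{ws}$ are linearly independent over the polynomials. So \eqref{eq:claim} identifies the term of degree $d$ of each $F_w$. Applying Lemma~\ref{lem:schur} to each $F_w$, we obtain
\[
\theta^G(s+\lambda)=\sum_jc(M,\cO_j)\,\theta\bigl(G_\R\cdot(s+\cO_j),\lambda\bigr).
\]
Summing over $\bO'$ completes the proof.
\end{proof}

\section{Further Remarks and Conjectures}\label{sec:remarks}

\subsection{Examples}\label{subsec:examples}

If $\bO=\{0\}$, then $\lambda=\rho_\g$ and $q=D$, and \eqref{eq:theta} is the Weyl denominator formula. If $\bO$ is regular, then $\lambda=0$ and $\theta(\cO,0)=\cF[\cO]$, as in the original formula of Kirillov.

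The boundary terms appear already for $\op{Sp}(4,\R)$. Take $\bO=[2,2]$ and $\lambda=(1,0)$. Then $P$ is the union of $\bO$ and the minimal orbit, and $\Pi$ has order two. Let $M_+$ and $M_-$ be the lowest weight modules with lowest weights $(1,1)$ and $(2,2)$. Both have multiplicity one on the same orbit $\cO$. Let $\cO'$ be the minimal orbit in its closure. The support of $\gr\widehat M_\pm$ is the double cover $t^2=\det S$ of the space of symmetric $2\times2$ matrices. The nontrivial element of $\Pi$ acts by $t\mapsto-t$, and \eqref{eq:c} gives
\[
\theta(M_\pm)=\theta(\cO,\lambda)\pm\tfrac14\,\theta(\cO',\lambda).
\]

This can be checked on the compact Cartan subalgebra, where $D=4xy(x^2-y^2)$. There $D\cF[\cO]=y-x$ and $D\cF[\cO']=2(x^2-y^2)$. By \eqref{eq:theta},
\[
D\,\theta(\cO,\lambda)=\sinh y-\sinh x,\qquad D\,\theta(\cO',\lambda)=4(\cosh x-\cosh y).
\]
We find $D\theta(M_+)=e^{-x}-e^{-y}$ and $D\theta(M_-)=e^y-e^x$. These are the numerators of the two generalized Verma modules. In particular, the character is not determined by $\cO$, $\lambda$ and $\dim\Gamma$ alone.

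For a nonabelian example, take the split group $G_2$ and $\bO=G_2(a_1)$. Then $\Pi=S_3$. Let $\cO$ be the real form with component group $S_3$, and let $\cO'$ and $\cO''$ be the real orbits of dimensions $8$ and $6$. Label the three admissible data on $\cO$ by the character $\chi$ of $S_3$ on the fiber of $\overline E$ over $\cO''_K$. Theorem~\ref{thm:distinguished} gives
\[
\theta(\pi_\chi)=\chi(1)\,\theta(\cO,\lambda)+\tfrac14\chi((12))\,\theta(\cO',\lambda)+\tfrac19\chi((123))\,\theta(\cO'',\lambda).
\]

\subsection{Conjectures}\label{subsec:conjectures}

Integrality enters when we let the whole of $W$ act on coherent families. For nonintegral $\lambda$, the argument of Section~\ref{subsec:sectors} only produces vectors that are isotypic for a subgroup of $W$. Such a vector can involve several Springer representations, and our method does not recover it from its leading term. Theorem~\ref{thm:general} covers nonintegral representations that are induced, but it does not separate their irreducible constituents. The general nonintegral case remains open, as does a formula on the parts of $G_\R$ outside the image of the exponential map.

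One nonintegral case seems close at hand. For the metaplectic special unipotent representations, $W\lambda$ still lies in a single coset of the weight lattice. Both the smooth covers and the quantization of admissible data are available in that setting \cite{JLSY,Yu}.

\begin{conjecture}
Theorem~\ref{thm:distinguished} holds for the metaplectic group, with the metaplectic special piece in place of $P$.
\end{conjecture}

In rank one, this predicts that the two halves of the oscillator representation have characters $\theta(\cO,\frac12)\pm\frac14\theta(\{0\},\frac12)$. On the compact Cartan subalgebra, the predicted numerators are $-e^{\mp x/2}$, which are the correct ones.

\begin{thebibliography}{AIMV}

\bibitem[Ac]{Ac} P.~Achar, \emph{An order-reversing duality map for conjugacy classes in Lusztig's canonical quotient}, Transform. Groups \textbf{8} (2003).

\bibitem[ABV]{ABV} J.~Adams, D.~Barbasch, D.~Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. \textbf{104}, 1992.

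\bibitem[AIMV]{AIMV} J.~Adams, A.~Ionov, L.~Mason-Brown, D.~Vogan, \emph{The unitarity of Arthur packets for real reductive groups}, arXiv:2606.01609.

\bibitem[BT]{BT} D.~Barbasch, P.~Trapa, \emph{Stable combinations of special unipotent representations}, arXiv:1010.6297.

\bibitem[BV85]{BV85} D.~Barbasch, D.~Vogan, \emph{Unipotent representations of complex semisimple groups}, Ann. of Math. \textbf{121} (1985).

\bibitem[EG00]{EG00} D.~Edidin, W.~Graham, \emph{Riemann--Roch for equivariant Chow groups}, Duke Math. J. \textbf{102} (2000).

\bibitem[EG05]{EG05} D.~Edidin, W.~Graham, \emph{Nonabelian localization in equivariant $K$-theory and Riemann--Roch for quotients}, Adv. Math. \textbf{198} (2005).

\bibitem[FJLS]{FJLS} B.~Fu, D.~Juteau, P.~Levy, E.~Sommers, \emph{Local geometry of special pieces of nilpotent orbits}, arXiv:2308.07398.

\bibitem[HO]{HO} B.~Harris, Y.~Oshima, \emph{Irreducible characters and semisimple coadjoint orbits}, arXiv preprint, October 2017.

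\bibitem[Jo]{Jo} A.~Joseph, \emph{Goldie rank in the enveloping algebra of a semisimple Lie algebra, I, II}, J. Algebra \textbf{65} (1980).

\bibitem[JLSY]{JLSY} D.~Juteau, P.~Levy, E.~Sommers, S.~Yu, \emph{Lusztig's special pieces conjecture}, arXiv:2607.15406.

\bibitem[Ka]{Ka} T.~Kawasaki, \emph{The Riemann--Roch theorem for complex $V$-manifolds}, Osaka J. Math. \textbf{16} (1979).

\bibitem[KV]{KV} A.~Knapp, D.~Vogan, \emph{Cohomological induction and unitary representations}, Princeton University Press, 1995.

\bibitem[LY]{LY} N.~C.~Leung, S.~Yu, \emph{Equivariant deformation quantization and coadjoint orbit method}, Duke Math. J. \textbf{170} (2021).

\bibitem[LMM]{LMM} I.~Losev, L.~Mason-Brown, D.~Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem[LO]{LO} I.~Losev, V.~Ostrik, \emph{Classification of finite-dimensional irreducible modules over $W$-algebras}, Compos. Math. \textbf{150} (2014).

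\bibitem[Lu]{Lu} G.~Lusztig, \emph{Notes on unipotent classes}, Asian J. Math. \textbf{1} (1997).

\bibitem[Ro78]{Ro78} W.~Rossmann, \emph{Kirillov's character formula for reductive Lie groups}, Invent. Math. \textbf{48} (1978).

\bibitem[Ro90]{Ro90} W.~Rossmann, \emph{Nilpotent orbital integrals in a real semisimple Lie algebra and representations of Weyl groups}, in Progr. Math. \textbf{92}, 1990.

\bibitem[SV98]{SV98} W.~Schmid, K.~Vilonen, \emph{Two geometric character formulas for reductive Lie groups}, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem[SV00]{SV00} W.~Schmid, K.~Vilonen, \emph{Characteristic cycles and wave front cycles of representations of reductive Lie groups}, Ann. of Math. \textbf{151} (2000).

\bibitem[So]{So} E.~Sommers, \emph{Lusztig's canonical quotient and generalized duality}, J. Algebra \textbf{243} (2001).

\bibitem[Ta]{Ta} T.~Tanisaki, \emph{Holonomic systems on a flag variety associated to Harish-Chandra modules and representations of a Weyl group}, Adv. Stud. Pure Math. \textbf{6} (1985).

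\bibitem[Th]{Th} R.~Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992).

\bibitem[Va]{Va} V.~S.~Varadarajan, \emph{Harmonic analysis on real reductive groups}, Lecture Notes in Math. \textbf{576}, 1977.

\bibitem[Ve]{Ve} M.~Vergne, \emph{Geometric quantization and equivariant cohomology}, First European Congress of Mathematics, Vol.~I, 1994.

\bibitem[Vo81]{Vo81} D.~Vogan, \emph{Representations of real reductive Lie groups}, Progr. Math. \textbf{15}, 1981.

\bibitem[Vo91]{Vo91} D.~Vogan, \emph{Associated varieties and unipotent representations}, in Progr. Math. \textbf{101}, 1991.

\bibitem[Yu]{Yu} S.~Yu, \emph{Special unipotent representations and the coadjoint orbit method}, arXiv:2607.20144.

\end{thebibliography}

\end{document}
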